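\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,esint}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Mp}{\mathbb M_+}
\newcommand{\A}{\mathbb A}
\newcommand{\NN}{\mathcal N}
\newcommand{\bi}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity in compressible elasticity]{Partial Regularity of Energy-Minimal Deformations in Compressible Nonlinear Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

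\begin{abstract}
We prove that minimizers of the Neo-Hookean energies $\int |Dh|^p+\phi(J_h)$, where $p\ge n\ge3$ and $\phi$ blows up at zero, are smooth and have positive Jacobian on an open set of full measure. For logarithmic or mild power blow-up, this holds for every local minimizer in every dimension. In dimension three it holds for any power blow-up, when the energy is minimized among cellular deformations. These form a closed class containing the weak limits of Sobolev homeomorphisms. The main tool is a cut-off theorem that keeps the Jacobian positive and whose cost is linear in the excess energy.
\end{abstract}

\maketitle

\section{Introduction}
A mapping $h\in W^{1,n}(\Omega,\R^n)$ on a bounded open set $\Omega\subset\R^n$ is \emph{orientation preserving} if $J_h=\det Dh>0$ almost everywhere. In Nonlinear Elasticity this property is enforced by the stored energy, which makes total compression infinitely expensive. The model case is the Neo-Hookean energy
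\begin{equation}\label{eq:neo}
\mathcal E^p[h]=\int_\Omega |Dh(x)|^p+\phi(J_h(x))\,dx,\qquad p\ge n\ge 3.
\end{equation}
Here $|\cdot|$ is the Euclidean norm of a matrix, $\phi=\infty$ on $(-\infty,0]$, and $\phi$ is smooth, positive and convex on $(0,\infty)$, with
\begin{equation}\label{eq:phi}
\lim_{t\to0^+}\phi(t)=\infty,\qquad C^{-1}\phi(t)\le\phi(2t)\le C\phi(t).
\end{equation}

The existence of minimizers goes back to Ball \cite{Ball77}. Most of what is known about their regularity holds for every mapping of finite energy, and comes from the theory of mappings of finite distortion \cite{HK}. A recent example is the theorem of Dole\v zalov\'a, Onninen, Y.~Zhu and Z.~Zhu \cite{DOZZ}. It gives the optimal global integrability of $\log(e+1/J_h)$ for a homeomorphism whose distortion $K_h=|Dh|^n/J_h$ is integrable with a power at least $\frac1{n-1}$. One expects much more of a minimizer: it should be smooth, with $1/J_h$ locally bounded, outside a small closed set.

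For strongly quasiconvex integrands of polynomial growth, smoothness outside a closed null set is the theorem of Evans \cite{Evans}; see also \cite{AF}. Fusco and Hutchinson \cite{FH} treated polyconvex models that stay finite when $J_h\le0$. Singularities do occur for polyconvex integrands \cite{GT}. None of these regularity theorems allows the energy to blow up as $J_h\to0$, a gap emphasized by Ball \cite{Ball02}. For such energies there are planar results that assume additional regularity of the minimizer \cite{BOP,Foss}. We know of no unconditional result for \eqref{eq:neo} when $n\ge3$. The obstacle is the Caccioppoli inequality. Its proof compares $h$ with $\eta h+(1-\eta)a$, where $a$ is affine and $\eta$ is a cut-off function, and this mapping generally has infinite energy.

In this work we overcome this obstacle. A mapping of finite energy is a \emph{local minimizer} if its energy cannot be lowered by changing it in a ball $B\subset\subset\Omega$.

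\begin{thm}\label{thm:free}
Let $p\ge n\ge3$ and let $\phi$ satisfy \eqref{eq:phi}. Assume that
\begin{equation}\label{eq:mild}
\phi(st)\le Cs^{-q}\phi(t)\quad\text{for } 0<s\le1,\ t>0,\qquad\text{where } 0<q<\frac{p}{(n-1)p-n}.
\end{equation}
Then for every local minimizer $h$ of $\mathcal E^p$ there is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ such that $h\in C^\infty(\Omega_0,\R^n)$ and $J_h>0$ everywhere in $\Omega_0$.

When $n=3$, the same holds if \eqref{eq:mild} is replaced by $\phi(t)\ge ct^{-q}$, where $q>0$ and $\frac3p+\frac1q<\frac12$.
\end{thm}

Condition \eqref{eq:mild} covers the usual logarithmic volumetric terms, such as $\phi(t)=t^2-2\log t$, and the function $\log(e+1/t)$ of \cite{DOZZ}. No boundary condition is involved. The theorem also applies to minimizers among mappings that are injective a.e., since a local change of finite energy preserves the degree and hence the multiplicity a.e.

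In the physical dimension we can allow every $\phi$ satisfying \eqref{eq:phi}, provided that non-interpenetration of matter is built into the class of deformations. In the plane the appropriate class consists of monotone mappings \cite{IO}. Its counterpart in space is as follows. A nonempty compact set in $\R^3$ is \emph{cellular} if it has arbitrarily small open neighborhoods homeomorphic to $\R^3$. Let $\Omega,\Omega'\subset\R^3$ be bounded Lipschitz domains and let $\varphi\colon\partial\Omega\to\partial\Omega'$ be a homeomorphism. We denote by $\mathscr C_\varphi$ the class of continuous mappings $h\colon\overline\Omega\to\overline{\Omega'}$ in $W^{1,3}(\Omega,\R^3)$ such that $h=\varphi$ on $\partial\Omega$ and $h^{-1}(y)$ is cellular for every $y\in\Omega'$. This class contains the $W^{1,3}$-homeomorphisms with boundary values $\varphi$ and all their weak limits; see Lemma~\ref{le:closed}.

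\begin{thm}\label{thm:cell}
Let $n=3$, $p\ge3$, and let $\phi$ satisfy \eqref{eq:phi}. If $\mathscr C_\varphi$ contains a mapping of finite energy, then $\mathcal E^p$ attains its minimum on $\mathscr C_\varphi$. Every minimizer is a $C^\infty$-diffeomorphism between open subsets of full measure in $\Omega$ and $\Omega'$.
\end{thm}

Both theorems follow from a statement about general energies $\int W(Dh)$. Let $\Mp$ be the set of $n\times n$ matrices with positive determinant, and let $B_r=B(0,r)$. Let $W\ge0$ be smooth on $\Mp$ and infinite elsewhere, and put $\Phi=1+W$. We consider the following conditions.
\begin{itemize}
\item[(W1)] $\Phi(F)\ge c|F|^n$.
\item[(W2)] $|F^TDW(F)|+|DW(F)F^T|\le C\Phi(F)$ on $\Mp$.
\item[(W3)] For each compact $\mathcal K\subset\Mp$ there is $c>0$ such that, for all $A\in\mathcal K$ and $\psi\in W^{1,n}_0(B_1,\R^n)$,
\[\int_{B_1}\big(W(A+D\psi)-W(A)\big)\,dx\ge c\int_{B_1}|D\psi|^2\,dx.\]
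\item[(W4)] There are $\beta,\gamma>0$ such that, with $I_t=\operatorname{diag}(1,\dots,1,t)$,
\[t\,\Phi(t^\beta FI_t^{-1})\le Ct^\gamma\,\Phi(F)\qquad\text{for }F\in\Mp,\ 0<t\le1.\]
\end{itemize}
Condition (W2) consists of Ball's two stress bounds \cite{Ball02}, and (W3) is a strong form of $W^{1,n}$-quasiconvexity \cite{BM}. Condition (W4) allows a hypersurface to be mapped to a point with finite energy. Throughout the paper we treat two cases in parallel:
\begin{itemize}
\item[(A)] $n\ge3$ and (W4) holds;
\item[(B)] $n=3$ and the mappings are cellular.
\end{itemize}
Here a mapping between open subsets of $\R^3$ is \emph{cellular} if it is continuous and proper and all its fibers are cellular sets. In case (B), a local minimizer means a cellular mapping of finite energy whose energy cannot be lowered by a change in a ball that leaves it cellular.

\begin{thm}\label{thm:general}
Let $W$ satisfy {\rm(W1)--(W3)}. In each of the cases {\rm(A)} and {\rm(B)}, every local minimizer of $\int_\Omega W(Dh)\,dx$ is smooth, with positive Jacobian, on an open subset of full measure in $\Omega$.
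\end{thm}

The main step is a substitute for $\eta h+(1-\eta)a$. We measure the distance from the identity by
\[V(F)=\min\{1,|F-I|^2\}\,\Phi(F),\qquad F\in\Mp.\]
Let $\NN_\delta(U)$ be the set of orientation preserving $u\in W^{1,n}(U,\R^n)$ with $|u(x)-x|\le\delta$ in $U$. In case (B) we also require that $u^{-1}(y)$ be cellular whenever $\overline{B(y,\delta)}\subset U$.

\begin{thm}\label{thm:cut}
Let $W$ satisfy {\rm(W1)} and {\rm(W2)}. In each of the cases {\rm(A)} and {\rm(B)} there is $C=C(n,W)$ with the following property. For all $\varepsilon,M>0$ there is $\delta\in(0,\varepsilon)$ such that, if
\[u\in\NN_\delta(B_1),\qquad \int_{B_1}V(Du)\,dx\le M,\qquad \tfrac12\le r\le1-3\varepsilon,\]
then there are $u^+,u^-\in\NN_\varepsilon(B_1)$ with
\[u^+=\id,\quad u^-=u\quad\text{in }B_{r-\varepsilon},\qquad\quad u^+=u,\quad u^-=\id\quad\text{outside }B_{r+\varepsilon},\]
and, on the shell $S=B_{r+\varepsilon}\setminus\overline{B_{r-\varepsilon}}$,
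\begin{equation}\label{eq:cut}
\int_SV(Du^\pm)\,dx\le C\int_S\Big(V(Du)+\frac{|u(x)-x|^2}{\varepsilon^2}\Big)dx.
\end{equation}
\end{thm}

Cut-off constructions that preserve orientation are known for planar bi-Lipschitz and quasiconformal mappings \cite{BKr,BKa}, and for $W^{1,p}$ with $p<n$ by convex integration \cite{KRW}. We pull $u$ back by an immersion of a perforated shell, on finer and finer scales, until it becomes the identity. This idea comes from Kirby's torus trick \cite{Kirby} and Sullivan's Lipschitz version of it \cite{Sullivan}. Immersions, the Schoenflies theorem and normal surfaces also enter the recent solution of the three-dimensional Ball--Evans problem \cite{OpenAI}. The intermediate mappings there may collapse whole balls, and energies that blow up as $J_h\to0$ are not controlled.

Our task is to fill the perforations with positive Jacobian, and at a cost linear in the excess. We first collapse each hole to a null set by a change of variables that degenerates extremely fast. A conjugation then makes the cost of this collapse negligible.

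\section{Preliminary}
The letters $C$ and $c$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on $n$ and $W$, while $C_M$ may also depend on $M$. For $P\in\Mp$ we write $\bi P=\max\{|P|,|P^{-1}|\}$, and for a mapping $u$ we write
\[e_u(x)=V(Du(x))+|u(x)-x|^2.\]

\subsection{The excess density}
By (W1) and the continuity of $W$,
\begin{equation}\label{eq:V}
c\big(|F-I|^2+|F-I|^n\big)\le V(F)\le\Phi(F)\le C\big(1+V(F)\big).
\end{equation}

\begin{lem}\label{le:mult}
There is $m=m(n,W)$ such that for all $F,P,Q\in\Mp$,
\begin{align}
\Phi(PFQ^{-1})&\le C(\bi P\bi Q)^m\,\Phi(F),\label{eq:multPhi}\\
V(PFQ^{-1})&\le C(\bi P\bi Q)^m\big(V(F)+|P-Q|^2\big).\label{eq:multV}
\end{align}
\end{lem}
\begin{proof}
By (W2), the derivatives of $t\mapsto\log\Phi(e^{tH}F)$ and $t\mapsto\log\Phi(Fe^{tH})$ are bounded by $C|H|$. The polar decomposition gives $P=e^{H_1}e^{H_2}$ with $|H_1|\le C$ and $|H_2|\le C\log\bi P$, and likewise for $Q^{-1}$. This proves \eqref{eq:multPhi}. Next,
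\[PFQ^{-1}-I=P(F-I)Q^{-1}+(P-Q)Q^{-1},\]
and $\min\{1,|P-Q|^2\}\Phi(F)\le C(|P-Q|^2+V(F))$ by \eqref{eq:V}. Hence \eqref{eq:multV} follows, after increasing $m$ by $2$.
\end{proof}

The left-hand sides do not change if $P$ and $Q$ are multiplied by the same positive number. We will use this repeatedly.

\subsection{Orientation preserving mappings}
Let $u\in W^{1,n}(\Omega,\R^n)$ be orientation preserving. Then $u$ has a continuous representative, which is differentiable a.e.\ and maps null sets to null sets. Preimages of null sets are null as well. Moreover,
\begin{equation}\label{eq:hull}
u(U)\subset\conv u(\partial U)
\end{equation}
for every open $U\subset\Omega$ such that $u$ is continuous on $\overline U$, and
\begin{equation}\label{eq:modulus}
|u(x)-u(x')|^n\le\frac{C}{\log(\rho/|x-x'|)}\int_{B(x,\rho)}|Du|^n\qquad\text{if }x'\in B(x,\rho)\subset\Omega.
\end{equation}
See \cite[Chapters 2 and 4]{HK} for these facts.

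\begin{lem}\label{le:sup}
If $B(x_0,1)\subset\Omega$ and $t=\min\{1,|u(x_0)-x_0|\}$, then $t^{n+2}\le C\int_{B(x_0,1)}e_u$.
\end{lem}
\begin{proof}
Let $t/4<\rho<t/2$. By \eqref{eq:hull} there is $x\in\partial B(x_0,\rho)$ with $|u(x)-x_0|\ge t$, and so $|u(x)-x|\ge t/2$. For a.e.\ such $\rho$, the Sobolev inequality on the sphere gives
\[\frac t2\le C\Big(\fint_{\partial B(x_0,\rho)}|u-x|^2\Big)^{1/2}+C\rho\Big(\fint_{\partial B(x_0,\rho)}|Du-I|^n\Big)^{1/n}.\]
Thus the mean of $e_u$ over the sphere is at least $ct^2$. Now integrate in $\rho$.
\end{proof}

\subsection{Immersions}
Let $\T^n=\R^n/\Z^n$. We need the following case of the classification of immersions of open manifolds \cite{Hirsch,Phillips}.

\begin{prop}\label{prop:hirsch}
Let $U\subsetneq\T^n$ be open and connected, and let $\mathcal Y$ be $\R^n$ or $\T^n$. Then $f\mapsto(f,Df)$ induces a bijection from the regular homotopy classes of orientation preserving immersions $U\to\mathcal Y$ onto the homotopy classes of mappings $U\to\mathcal Y\times\Mp$.
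\end{prop}

\subsection{Cellular mappings and normal spheres}
This subsection is needed only in case (B). Cellular sets are connected, so the preimage of a connected set under a cellular mapping is connected. The next result is the theorem of Armentrout and Siebenmann \cite{Arm,Sieb}, combined with the smoothing of homeomorphisms in dimension three \cite{Moise,Munkres}.

\begin{prop}\label{prop:arm}
Let $u\colon G\to G'$ be a cellular mapping between open subsets of $\R^3$. For every $\eta>0$ there is a diffeomorphism $v$ of $G'$ onto $G$ such that $|u(v(y))-y|<\eta$ for all $y\in G'$.
\end{prop}

Given a triangulation of $\R^3$, a closed embedded surface is \emph{normal} if it meets each tetrahedron in disjoint triangles, each cutting off a vertex, and quadrilaterals, each separating two opposite edges.

\begin{prop}\label{prop:normal}
Let $\Sigma$ be a smoothly embedded $2$-sphere in general position, meeting the edges in $w$ points. Let $T$ be the union of the tetrahedra that meet $\Sigma$. If $0\notin T$ and $\Sigma$ separates $0$ from $\infty$, then $T$ contains a normal sphere that separates $0$ from $\infty$ and meets the edges in at most $w$ points.
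\end{prop}

This is the Kneser--Haken normalization; see \cite[Chapter 3]{Matveev}. The procedure consists of isotopies and compressions within $T$ that do not increase $w$, and of discarding spheres that lie in a single tetrahedron. It turns spheres into unions of spheres and preserves the class in $H_2(T;\Z_2)$. Hence one of the resulting spheres separates $0$ from $\infty$.

\section{Proof of Theorem \ref{thm:cut}}
We first show how to fill one hole. Let $\A=\{1<|x|<9\}$. In Sections \ref{sec:three} and \ref{sec:fill} we assume that
\begin{equation}\label{eq:standing}
u\in\NN_\delta(\A),\qquad\delta\le\tfrac1{100},\qquad\int_\A V(Du)\,dx\le M.
\end{equation}
For $k\ge1$ put
\[r_k=2+\frac1k,\qquad U_k=\overline{B_{3/2}}\cup\{x\in\A:|u(x)|<r_k\},\qquad K=\bigcap_{k\ge1}U_k.\]
The sets $U_k$ are open, $\overline{U_{k+1}}\subset U_k\subset B_{3.1}$, and $K$ is compact. By \eqref{eq:modulus} there are integers $100\le\nu_k\le\exp(C_Mk^{2n})$ such that
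\begin{equation}\label{eq:nu}
|u(x)-u(x')|\le\frac{r_k-r_{k+1}}{100}\qquad\text{if }\ \tfrac32\le|x|\le4,\quad|x-x'|\le\frac{10}{\nu_k}.
\end{equation}
In particular, $\dist(U_{k+1},\R^n\setminus U_k)\ge1/\nu_k$.

\subsection{Two lemmas in dimension three}\label{sec:three}
In case (B) we need a ball between $U_{k+1}$ and $U_k$, with a bound on its distortion. A reader interested only in case (A) may go on to Section \ref{sec:fill}.

\begin{lem}\label{le:lattice}
Let $L\ge2$ be an integer. Let $\Sigma\subset[-4,4]^3$ be an embedded $2$-sphere which is a union of triangles with vertices in $L^{-1}\Z^3$, and let $D$ be the compact region it bounds. Then there is a locally $L^C$-bi-Lipschitz embedding $g\colon\overline{B_1}\to\R^3$ such that
\[D\subset g(B_{1/2}),\qquad g(\overline{B_1})\subset\{x:\dist(x,D)\le2/L\}.\]
The constant $C$ is absolute.
\end{lem}
\begin{proof}
Call a mapping \emph{controlled} if it is locally $L^C$-bi-Lipschitz. Call a point \emph{simple} if its coordinates are rational with denominators at most $L^C$. In $[-5,5]^3$ there are at most $L^C$ simple points, and a nondegenerate simplex with simple vertices is a controlled affine image of a standard simplex.

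\textbf{Step 1: A collar.}
Cut $[-5,5]^3$ by the planes of the triangles of $\Sigma$ and by the planes $x_i\in L^{-1}\Z$. By Cramer's rule, the resulting convex cells have simple vertices. Each $j$-dimensional cell has a simple point in its relative interior, namely the mean of $j+1$ affinely independent vertices. Take the derived subdivision with respect to these points. Its simplices have diameter less than $2/L$, and $D$ is a full subcomplex.

Let $\vartheta$ be affine on each simplex, equal to $0$ at the vertices in $D$, and equal to $1$ at the other vertices and outside the cube. Then $\{\vartheta\le\frac12\}$ is a regular neighborhood of the $3$-manifold $D$, so $\Sigma'=\{\vartheta=\frac12\}$ is a $2$-sphere \cite[Chapter 3]{RS}. A simplex meeting $\Sigma'$ is the join of a face on which $\vartheta=0$ and a face on which $\vartheta=1$. For points $x_0,x_1$ of these two faces, set
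\[\big(\tfrac12(x_0+x_1),t\big)\longmapsto(1-t)x_0+tx_1,\qquad\tfrac14\le t\le\tfrac34.\]
This is a controlled homeomorphism of $\Sigma'\times[\frac14,\frac34]$ onto $\{\frac14\le\vartheta\le\frac34\}$, where $\Sigma'$ has its path metric.

The sphere $\Sigma'$ consists of triangles and parallelograms with simple vertices. Cut the parallelograms along diagonals. By \cite{FPP}, the graph of a triangulated sphere with $j$ vertices has a straight-line planar embedding with vertices in $\Z^2\cap[0,2j]^2$. Its outer boundary is a triangle. Map the outer face onto a second copy of this triangle, and extend affinely over all faces. This identifies $\Sigma'$ with a doubled triangle, and hence with $\mathbb S^2$, in a controlled way.

\textbf{Step 2: Brown's argument with bounds.}
We follow \cite{Brown}, working in $\mathbb S^3=\R^3\cup\{\infty\}$ with the spherical metric. Put $D_+=\{\vartheta\ge\frac34\}\cup\{\infty\}$ and $D_-=\{\vartheta\le\frac14\}$. Step 1 gives a continuous $f\colon\mathbb S^3\to\mathbb S^3$ that sends $D_\pm$ to two antipodal points $z_\pm$ and is a homeomorphism between the complements. It is locally $(L/s)^C$-bi-Lipschitz wherever its values stay at distance $s$ from $z_\pm$, for $0<s\le1$.

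We use two elementary facts. First, a controlled embedding maps a ball of radius $s$ onto a set containing the ball of radius $L^{-C}s$ about the image of the center. Second, suppose that $B(z,2s)$ and $B(z',2s)$ are disjoint and $s\le\frac1{10}$. Then there is an $s^{-C}$-bi-Lipschitz homeomorphism of $\mathbb S^3$ that fixes $B(z,s)$ pointwise and maps $\mathbb S^3\setminus B(z',s)$ into $B(z,2s)$. To see this, project stereographically from $z'$ and use a radial mapping. All radii below are at least $L^{-C}$.

Choose a ball $B(a,2s_0)$ whose $f$-image lies within distance $\frac1{10}$ of the equator, and put $\mathbb D=\mathbb S^3\setminus B(a,s_0)$. By the two facts, there is a controlled homeomorphism $\psi_0$ that fixes a ball about $z_+$ and maps $f(\mathbb D)$ into $B(z_+,\frac12)$. Define
\[f_1=f^{-1}\circ\psi_0\circ f\quad\text{on }\mathbb D\setminus D_+,\qquad f_1=\id\quad\text{on }D_+.\]
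The mapping $f_1$ is continuous, and it is the identity on the $f$-preimage of the fixed ball. Its only nontrivial fiber is $D_-$, which is sent to a point $b$. It is locally $(L/s)^C$-bi-Lipschitz outside $f^{-1}(B(z_-,s))$, and its image omits $B(a,2s_0)$.

Let $O=f^{-1}(B(z_-,\frac12))\subset\mathbb D\cap\{\vartheta<\frac34\}$. Since $f^{-1}\circ\psi_0$ is controlled on $B(z_-,\frac12)$, there are radii $s_1\le s_0$ and $s_2$ with
\[B(b,2s_1)\subset f_1(O),\qquad f_1\big(f^{-1}(B(z_-,s_2))\big)\subset B(b,s_1/2).\]
Take a controlled homeomorphism $\psi_1$ that fixes $B(b,s_1)$ and maps $f_1(\mathbb D)$ into $B(b,2s_1)$. Then $f_1^{-1}\circ\psi_1\circ f_1$, extended by the identity on $D_-$, is an embedding of $\mathbb D$ into $O$. It is the identity on $f_1^{-1}(B(b,s_1))$ and a composition of controlled mappings elsewhere. Finally, precompose it with a controlled homeomorphism $\overline{B_1}\to\mathbb D$ under which $B_{1/2}$ covers $\mathbb S^3\setminus B(a,2s_0)\supset D$.
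\end{proof}

\begin{lem}\label{le:ball}
Assume \eqref{eq:standing} in case {\rm(B)}. For every $k\ge1$ there is a locally $\exp(C_Mk^6)$-bi-Lipschitz embedding $g_k\colon\overline{B_1}\to U_k$ with $\overline{U_{k+1}}\subset g_k(B_{1/2})$.
\end{lem}
\begin{proof}
Write $\nu=\nu_k$ and $\rho=r_k-r_{k+1}$. The mapping $u$ is cellular from $G=u^{-1}(G')$ onto $G'=\{\frac54<|y|<5\}$.

\textbf{Step 1: A level set with few crossings.}
Take the standard triangulation of $\R^3$, with six tetrahedra in each cube, whose vertex set is $\xi+\nu^{-1}\Z^3$. Let $\Gamma$ be the union of its edges. By Fubini's theorem we can choose $\xi\in[0,1/\nu]^3$ so that $u$ is locally absolutely continuous on the edges in $G$, is differentiable with positive Jacobian at $\mathcal H^1$-a.e.\ point of $\Gamma\cap G$, and satisfies
\[\int_{\Gamma\cap G}|Du|\,d\mathcal H^1\le C_M\nu^2.\]
Apply the one-dimensional area formula to $|u|$. It gives $r$ within $\rho/10$ of $\frac12(r_k+r_{k+1})$ such that $\Gamma\cap\{|u|=r\}$ consists of $w\le C_M\nu^2/\rho$ points $x_1,\dots,x_w$. We may also require that no $x_i$ be a vertex, and that $u$ be differentiable at each $x_i$ with $J_u(x_i)>0$. Then $x_i$ is isolated in its fiber. Fibers are connected, so $u^{-1}(u(x_i))=\{x_i\}$.

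\textbf{Step 2: A sphere with few crossings.}
Choose $t_0<1/\nu$ so that the balls $B(x_i,t_0)$ are disjoint and each meets $\Gamma$ only in a diameter. Next choose open spherical caps $\Delta_i\subset\partial B_r$ centered at $u(x_i)$, then $t<t_0/2$, and then smaller concentric caps $\Delta_i'$, so that
\[u^{-1}(\overline{\Delta_i})\subset B(x_i,t_0),\qquad u\big(\overline{B(x_i,2t)}\big)\cap\partial B_r\subset\Delta_i,\qquad u^{-1}(\overline{\Delta_i'})\subset B(x_i,t).\]
Let $v$ be given by Proposition \ref{prop:arm}. Since $u$ is proper, for small $\eta<\rho/100$ we have
\begin{gather*}
v(\overline{\Delta_i})\subset B(x_i,t_0),\qquad v(\partial B_r\setminus\Delta_i)\cap\overline{B(x_i,2t)}=\emptyset,\\
v(\overline{\Delta_i'})\subset B(x_i,t),\qquad v\Big(\partial B_r\setminus\bigcup_i\Delta_i'\Big)\cap\Gamma=\emptyset.
\end{gather*}
The smooth sphere $\Sigma_0=v(\partial B_r)$ separates $0$ from $\infty$, because $|v(y)-y|\le\delta+\eta$.

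Let $Z_i$ be a round sphere about $x_i$, with radius in $(t,2t)$, that is transverse to $\Sigma_0$. The circles of $\Sigma_0\cap Z_i$ bound disks in $v(\Delta_i)$. Remove the maximal ones among these disks. What remains of $v(\overline{\Delta_i})$ is connected and therefore lies outside $Z_i$. So the connected set $v(\Delta_i')$ lies in one of the removed disks. The other removed disks lie in $B(x_i,t_0)\setminus\Gamma$. Their boundaries thus do not link the line through the edge at $x_i$, and so do not separate the two points of $Z_i\cap\Gamma$ on $Z_i$.

Fix one of these two points. Each boundary circle of a removed disk bounds a disk on $Z_i$ that misses this point. Any two such disks are disjoint or nested. Push them slightly inside $Z_i$, the larger ones deeper, and use them in place of the removed disks. At most one of them meets $\Gamma$, and it does so once. Doing this for all $i$ and rounding corners, we get an embedded sphere that meets $\Gamma$ transversally in at most $w$ points. It still separates $0$ from $\infty$, since it differs from $\Sigma_0$ only in the balls $B(x_i,t_0)$.

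\textbf{Step 3: A lattice sphere.}
Proposition \ref{prop:normal} now gives a normal sphere $\Sigma$. Up to an isotopy preserving every simplex, $\Sigma$ is determined by its numbers of triangles and quadrilaterals of each type. So we may place its vertices, in their given order, among the points that divide the edges into $w+1$ equal parts, and take its triangles flat. We realize a quadrilateral separating the edge $ab$ from the edge $cd$ as the relative boundary, in the tetrahedron, of the convex hull of $a$, $b$ and its four vertices. Using the same edge $ab$ for parallel quadrilaterals makes these hulls strictly nested, so all the pieces are disjoint. Thus $\Sigma-\xi$ satisfies the assumptions of Lemma \ref{le:lattice} with $L=\nu(w+1)\le\exp(C_Mk^6)$.

By \eqref{eq:nu}, we have $\big||u|-r\big|\le\rho/50$ within distance $2/L$ of $\Sigma$. So this neighborhood misses the two sets
\begin{align*}
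\overline{B_{1.9}}\cup u^{-1}\big(\{\tfrac32\le|y|\le r_{k+1}\}\big)&\supset\overline{U_{k+1}},\\
\{|x|\ge3.5\}\cup u^{-1}\big(\{r_k\le|y|\le4\}\big)&=\R^3\setminus U_k.
\end{align*}
Both are connected. Hence the first lies inside $\Sigma$ and the second outside, and Lemma \ref{le:lattice} gives $g_k$.
\end{proof}

\subsection{Filling a hole}\label{sec:fill}
We begin with a filling whose energy is merely bounded.

\begin{lem}\label{le:rough}
Assume \eqref{eq:standing}. There is an orientation preserving $v\in W^{1,n}(B_9,\R^n)$ with
\[v=u\ \text{ outside }B_5,\qquad v(B_5)\subset B_6,\qquad\int_{B_9}V(Dv)\,dx\le C_M.\]
In case {\rm(B)}, $v^{-1}(y)$ is cellular for $|y|<9-\delta$.
\end{lem}
\begin{proof}
Let $N=2n+2$. We write $E_k$ for any quantity of the form $\exp(C_Mk^{N-1})$. Define $Y(y)=\Lambda(|y|)\,y$, where
\[\Lambda(r)=0\ \text{ for }r\le2,\qquad\Lambda(r)=\exp\big(1-(r-2)^{-N}\big)\ \text{ for }2<r<3,\qquad\Lambda(r)=1\ \text{ for }r\ge3.\]
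Then $Y$ is a locally bi-Lipschitz homeomorphism of $\{|y|>2\}$ onto $\R^n\setminus\{0\}$, and
\begin{equation}\label{eq:Y}
\bi{e^{k^N}DY(u(x))}\le E_k\qquad\text{for a.e. }x\in U_k\setminus U_{k+1}.
\end{equation}

We will construct a continuous $X\colon\R^n\to\R^n$ with the following properties.
\begin{itemize}
\item[(i)] $X=\id$ outside $B_5$, $X(B_5)=B_5$, and $|X(K)|=0$.
\item[(ii)] $X$ is a locally bi-Lipschitz homeomorphism of $\R^n\setminus K$ onto $\R^n\setminus X(K)$, with $J_X>0$ a.e.\ there.
\item[(iii)] $\Phi\big(DY(u)\,Du\,(DX)^{-1}\big)J_X\le C_M\Phi(Du)$ a.e.\ in $B_9\setminus K$.
\end{itemize}
Given $X$, put $v=Y\circ u\circ X^{-1}$ on $B_9\setminus X(K)$, and $v=0$ on $X(K)$. Then $v$ is continuous, because $Y(u(x))\to0$ as $x\to K$. By (iii) and a change of variables, the integral of $\Phi(Dv)$ over $B_9\setminus X(K)$ is at most $C_M$. A continuous function that vanishes on a closed set and lies in $W^{1,n}$ of its complement lies in $W^{1,n}$ of the whole domain, as one sees by truncation. So $v\in W^{1,n}(B_9,\R^n)$, and $J_v>0$ a.e.\ because $|X(K)|=0$. In case (B) the set $X(K)$ will be a point. The other fibers of $v$ are then images under $X$ of fibers of $u$, and so are cellular.

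\textbf{Case (A).}
Let $t_k=\exp(-k^N/\beta)$ for $k\ge0$. Choose smooth $\zeta_k\colon\R^n\to[0,1]$ with $\zeta_k=0$ on $U_{k+1}$, $\zeta_k=1$ outside $U_k$, and $|\nabla\zeta_k|\le C\nu_k$. The function
\[\omega=\sum_{k\ge1}(t_{k-1}-t_k)\zeta_k\]
is of class $C^1$, with $|\nabla\omega|\le C_M$. It equals $1$ outside $U_1$, vanishes exactly on $K$, and satisfies $t_k\le\omega\le t_{k-1}$ on $U_k\setminus U_{k+1}$. Let $b$ be smooth and nondecreasing, with $b=0$ on $(-\infty,3.2]$ and $b=1$ on $[3.3,\infty)$. Put $X(x',x_n)=(x',X_n(x))$, where
\[X_n(x)=x_n-\int_{-\infty}^{x_n}\big(1-\omega(x',s)\big)\,ds+b(x_n)\int_{\R}\big(1-\omega(x',s)\big)\,ds.\]
Then $X$ is of class $C^1$ and is the identity outside a compact subset of $B_5$. Moreover,
\[|DX|\le C_M,\qquad\omega\le J_X=\partial_nX_n\le C\omega.\]
So $X$ is onto, its only nontrivial fibers are vertical segments in $K$, and $|X(K)|=0$. This gives (i) and (ii).

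We can write $DX=QI_\omega$ with $\bi Q\le C_M$. On $U_k\setminus U_{k+1}$, \eqref{eq:Y} gives $DY(u)=\omega^\beta P$ with $\bi P\le E_k$. By \eqref{eq:multPhi} and (W4), the left-hand side of (iii) is therefore at most
\[E_k\,\omega\,\Phi(\omega^\beta Du\,I_\omega^{-1})\le E_k\,t_{k-1}^\gamma\,\Phi(Du)\le C_M\Phi(Du).\]
Outside $U_1$, property (iii) is immediate from \eqref{eq:multPhi}.

\textbf{Case (B).}
Here $N=8$. Let $\lambda_k=\exp((k-1)^8-k^8)$. Let $\tau_k$ be a radial homeomorphism with $\tau_k(x)=\lambda_kx$ on $B_{1/2}$, $\tau_k=\id$ outside $B_{3/4}$, and $\bi{D\tau_k}\le C/\lambda_k$. With $g_k$ from Lemma \ref{le:ball}, let $\sigma_k=g_k\circ\tau_k\circ g_k^{-1}$, extended by the identity. This is a bi-Lipschitz homeomorphism of $\R^3$ with compact support in $U_k$, and
\[\bi{D\sigma_k}\le E_k\quad\text{a.e.},\qquad\bi{\lambda_k^{-1}D\sigma_k}\le\exp(C_Mk^6)\quad\text{a.e. in }g_k(B_{1/2})\supset\overline{U_{k+1}}.\]
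Put $X^k=\sigma_1\circ\dots\circ\sigma_k$. If $x\in U_k$ and $j<k$, then $\sigma_{j+1}\circ\dots\circ\sigma_k(x)\in U_{j+1}$. So the second bound applies to each of the factors $\sigma_1,\dots,\sigma_{k-1}$, and the chain rule gives
\begin{equation}\label{eq:Xk}
\bi{e^{k^8}DX^k}\le E_k\qquad\text{a.e. in }U_k.
\end{equation}
The compact sets $X^k(\overline{U_{k+1}})\subset X^k\circ g_k(B_{1/2})$ are decreasing, and their diameters are at most $E_ke^{-k^8}$. Hence they shrink to a point. Let $X$ map $K$ to this point, and let $X=X^k$ outside $U_{k+1}$. Then (i) and (ii) hold. By \eqref{eq:Y}, \eqref{eq:Xk} and \eqref{eq:multPhi}, the left-hand side of (iii) is at most $E_ke^{-3k^8}\Phi(Du)$ on $U_k\setminus U_{k+1}$. This proves (iii).
\end{proof}

We now improve the bound $C_M$ to a linear one.

\begin{lem}\label{le:fill}
For every $M$ there is $\delta_M>0$ with the following property. If \eqref{eq:standing} holds with $\delta\le\delta_M$, then there is an orientation preserving $\hat u\in W^{1,n}(B_9,\R^n)$ such that $\hat u=u$ outside $B_8$, $\hat u(B_8)\subset B_{8+\delta}$, and
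\[\int_{B_9}V(D\hat u)\,dx\le C\int_\A e_u\,dx.\]
The constant $C$ does not depend on $M$. In case {\rm(B)}, $\hat u^{-1}(y)$ is cellular for $|y|<9-\delta$.
\end{lem}
\begin{proof}
Let $t=\max\{|u(x)-x|:5\le|x|\le8\}$, so that $t\le\delta$. If $t=0$, take $\hat u=\id$ in $B_8$. Otherwise let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,6]$ and $\chi=1$ on $[7,\infty)$. Fix an integer $L$ with $nL\ge\max\{2m+5,n+3\}$. With $v$ from Lemma \ref{le:rough}, define
\[\theta(x)=t+(1-t)\chi(|x|),\qquad Z(x)=\theta(x)^Lx,\qquad\hat u=Z\circ v\circ Z^{-1}.\]
Since $Z$ is a diffeomorphism equal to the identity outside $B_7$, only the estimate needs proof.

On $B_6$ we have $Z(x)=t^Lx$. Hence, if $\delta_MC_M\le1$, Lemma \ref{le:sup} gives
\[\int_{Z(B_5)}V(D\hat u)=t^{nL}\int_{B_5}V(Dv)\le C_Mt^{n+3}\le t^{n+2}\le C\int_\A e_u.\]
Now let $5<|x|<8$. The function $\theta$ is $C$-Lipschitz and $\theta\ge t\ge|u(x)-x|$. So $\theta$ is comparable to $\theta(x)$ on the segment from $x$ to $u(x)$. The matrices $P=\theta(x)^{-L}DZ(u(x))$ and $Q=\theta(x)^{-L}DZ(x)$ therefore satisfy
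\[\bi P+\bi Q\le C\theta(x)^{-1},\qquad|P-Q|\le C\theta(x)^{-2}|u(x)-x|.\]
Also $J_Z\le C\theta^{nL-1}$. By \eqref{eq:multV},
\[V\big(D\hat u(Z(x))\big)J_Z(x)\le C\theta(x)^{nL-2m-5}e_u(x)\le Ce_u(x).\]
Integrating this inequality completes the proof.
\end{proof}

\subsection{An immersion of a perforated shell}\label{sec:imm}
Let $\kappa=10^{-3}$ and $\mathcal L_j=2^{-j}\Z^n$.

\begin{lem}\label{le:family}
There is a smooth $\R^n$-valued function $a(s,y)$ that vanishes for $s\le-1$ and has the following properties. For every integer $k\ge-1$ it is defined when $k\le s\le k+1$ and $\dist(y,\mathcal L_{k+1})\ge\kappa2^{-k}$. At such points $I+D_ya\in\Mp$, and
\[|\partial_s^iD_y^ja|\le C2^{jk}\quad(i+j\le2),\qquad|(I+D_ya)^{-1}|\le C2^{-k}.\]
\end{lem}
\begin{proof}
We apply Proposition \ref{prop:hirsch} three times. First, there is an immersion $\alpha\colon\T^n\setminus\{0\}\to\R^n$ such that $D\alpha$ is homotopic in $\Mp$ to the constant $I$. We regard $\alpha$ as a periodic function on $\R^n\setminus\mathcal L_0$.

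Second, the derivatives of $\alpha(y)$ and $\alpha(2y)$ are both null-homotopic on $(\R^n\setminus\mathcal L_1)/\Z^n$. So on this set there is a regular homotopy $\alpha_t$, $0\le t\le1$, from $\alpha(y)$ to $\alpha(2y)$. After multiplying by a large constant, we have $|(D\alpha)^{-1}|\le\frac12$ where $\dist(y,\mathcal L_0)\ge\kappa$, and $|(D\alpha_t)^{-1}|\le\frac12$ where $\dist(y,\mathcal L_1)\ge\kappa$.

Third, $y\mapsto y+\alpha(y)$ is now an immersion of $\T^n\setminus\overline{B_\kappa}$ into $\T^n$. It is homotopic to the inclusion, and its derivative is homotopic to $D\alpha$ through the matrices $\lambda I+D\alpha$, $0\le\lambda\le1$. So it is regularly homotopic to the inclusion. Lifting the homotopy, and correcting it by translations, we can write it as $y+\alpha^*_t(y)$, where $\alpha_t^*$ is periodic, $\alpha^*_0=0$ and $\alpha^*_1=\alpha$.

We use these homotopies only on compact sets. There we may take them smooth, and constant in $t$ near $0$ and $1$. Put
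\[a(s,y)=\alpha^*_{s+1}(y)\quad(-1\le s\le0),\qquad a(s,y)=\alpha_{s-k}(2^ky)\quad(k\le s\le k+1,\ k\ge0).\]
The definitions agree at integer values of $s$. The bounds follow from periodicity, compactness and $|(D\alpha_t)^{-1}|\le\frac12$.
\end{proof}

We can now prove the cut-off theorem.

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $R=R(n)\ge100$ be a large constant, fixed in Step 1. Dilate the domain and the target by $10R/\varepsilon$, and keep the notation $u$, $S$ and $\delta$ for the dilated objects. Let $d$ be the signed distance to the middle sphere of $S$, taken positive outside when we construct $u^+$ and positive inside when we construct $u^-$. Then $S=\{|d|<10R\}$, and $|D^2d|\le C/R$ on $S$. We construct a mapping $\tilde u$ equal to $\id$ on $\{d\le0\}$ and to $u$ on $\{d\ge5R\}$, with
\begin{equation}\label{eq:goal}
\int_SV(D\tilde u)\le C\int_Se_u.
\end{equation}
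After scaling back, this is \eqref{eq:cut}.

\textbf{Step 1: The holes and the immersion.}
On $\{d>0\}$ put
\[\ell=d/R,\qquad s=-\log_2\ell,\qquad\pi(x)=x+a(s(x),x).\]
Let $\mathcal P$ be the set of points $z$ with $0<\ell(z)\le4$ such that $z\in\mathcal L_j$ for some $j\ge0$ with $2^{-j}\ge\ell(z)/4$. For $z\in\mathcal P$ let $H_z=B(z,\ell(z)/100)$. Distinct points of $\mathcal P$ satisfy $|z-z'|\ge\frac14\min\{\ell(z),\ell(z')\}$, and $\ell$ is $R^{-1}$-Lipschitz. Hence the balls $10H_z$ are pairwise disjoint.

Suppose that $\pi(x)$ is not defined and $k\le s(x)\le k+1$. Then $|x-z|<2\kappa\ell(x)$ for some $z\in\mathcal L_{k+1}$. It follows that $z\in\mathcal P$ and $x\in\frac13H_z$. Thus $\pi$ is smooth on $\{0<d<8R\}\setminus\bigcup\frac12\overline{H_z}$, and $\pi=\id$ where $d\ge2R$. We have
\[D\pi=I+D_ya+\partial_sa\otimes\nabla s,\qquad|\nabla s|\le\frac C{R\ell},\qquad|D^2s|\le\frac C{(R\ell)^2}.\]
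By Lemma \ref{le:family}, the last term of $D\pi$ is a small perturbation when $R$ is large. So we can fix $R$ such that $J_\pi>0$ and
\begin{equation}\label{eq:pi}
|\pi(x)-x|\le R/2,\qquad\bi{\ell D\pi}\le C,\qquad|D^2\pi|\le C\ell^{-2}.
\end{equation}

\textbf{Step 2: Pulling back $u$.}
Let $G=\{0<d<7R\}\setminus\bigcup\overline{H_z}$. By \eqref{eq:pi} there are small constants $c_0,c_1>0$ with the following property. For $x\in G$, the mapping $\pi$ is defined on $B^x=B(x,c_0\ell(x))$, the mapping $\ell(x)\pi$ is $C$-bi-Lipschitz on $B^x$, and
\[B(\pi(x),c_1)\subset\pi(B^x)\subset B(x,R).\]
For $\delta<c_1$, let $u^*(x)$ be the unique point of $B^x$ with $\pi(u^*(x))=u(\pi(x))$. Then
\begin{equation}\label{eq:disp}
|u^*(x)-x|\le C\ell(x)\,|u(\pi(x))-\pi(x)|\le C\delta\ell(x).
\end{equation}
For small $\delta$, uniqueness shows that $u^*=(\pi|_{B^x})^{-1}\circ u\circ\pi$ on $G\cap\frac14B^x$. So $u^*$ is locally in $W^{1,n}$ and orientation preserving, with $Du^*=D\pi(u^*)^{-1}Du(\pi)D\pi$. From \eqref{eq:multV}, \eqref{eq:pi} and \eqref{eq:disp} we get
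\[e^*:=V(Du^*)+\ell^{-2}|u^*-x|^2\le C\,e_u\circ\pi\qquad\text{a.e. in }G.\]
A change of variables gives
\begin{equation}\label{eq:local}
\int_{G\cap B^x}e^*\le C|B^x|\int_{B(x,R)}e_u\le C\int_{B^x}\int_{B(y,2R)}e_u(z)\,dz\,dy.
\end{equation}
Cover $G$ by balls $B^x$ with bounded overlap. All the balls $B(y,2R)$ that occur lie in $S$. Summing \eqref{eq:local} and using Fubini's theorem, we obtain
\begin{equation}\label{eq:total}
\int_Ge^*\le C\int_Se_u.
\end{equation}

In case (B), let $y\in G$ lie outside all the balls $(1+C\delta)H_z$, with $d(y)<6R$. By \eqref{eq:disp},
\[(u^*)^{-1}(y)=(\pi|_{B^y})^{-1}\big(u^{-1}(\pi(y))\big),\]
and this set is cellular.

\textbf{Step 3: Filling the holes.}
Fix $z\in\mathcal P$, and conjugate $u^*$ by the similarity taking $H_z$ to $B_1$. By Step 2, we obtain a mapping in $\NN_{C\delta}(\A)$. The shell $9H_z\setminus\overline{H_z}$ is covered by a bounded number of balls $B^x$. So by \eqref{eq:local}, the $V$-energy of this mapping is at most $C\int_Se_u\le M'$, where $M'=M'(\varepsilon,M)$ does not depend on $z$. Choose $\delta$ so small that $C\delta\le\delta_{M'}$. Lemma \ref{le:fill} then gives a filling $\hat u_z$ on $9H_z$, equal to $u^*$ outside $8H_z$, with
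\[\int_{9H_z}V(D\hat u_z)\le C\int_{9H_z\setminus\overline{H_z}}e^*.\]

Let $\tilde u=\hat u_z$ on each $9H_z$, and $\tilde u=u^*$ on the rest of $G$. Let $\tilde u=u$ on $\{d\ge5R\}$ and $\tilde u=\id$ on $\{d\le0\}$. Summing over $z$ and using \eqref{eq:total} gives \eqref{eq:goal}. For small $\delta$ we have $|\tilde u(x)-x|\le\ell(x)$ on $\{0<d<7R\}$. Thus $\tilde u-\id$ is continuous and vanishes on $\{d\le0\}$, and so $\tilde u\in W^{1,n}$. Also $J_{\tilde u}>0$ a.e., and $|\tilde u-\id|\le\varepsilon$ after scaling back.

It remains to check the fibers in case (B). Since $\ell<d$, the mapping $\tilde u$ sends $\{d>0\}$ into itself, so the fibers over $\{d\le0\}$ are points. Over a point of $8.5H_z$, the fiber of $\tilde u$ is that of $\hat u_z$. Over any other point with $0<d<6R$ it is that of $u^*$, and over $\{d\ge6R\}$ it is that of $u$. All these fibers are cellular.
\end{proof}

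\section{Proof of Theorem \ref{thm:general}}
With Theorem \ref{thm:cut} available, we can adapt the scheme of Evans \cite{Evans}. Fix a compact set $\mathcal K\subset\Mp$. In this section constants may also depend on $\mathcal K$. A \emph{normalized minimizer} is a mapping of the form
\[u(x)=\rho^{-1}A^{-1}\big(h(x_0+\rho x)-y_0\big),\qquad A\in\mathcal K,\]
where $h$ is a local minimizer. It is a local minimizer for the integrand $W_A(F)=W(AF)$. Put
\[G_A(F)=W_A(F)-W_A(I)-DW_A(I):(F-I).\]
Use Taylor's formula when $|F-I|\le\frac12$, and \eqref{eq:V} and \eqref{eq:multPhi} otherwise. This gives
\begin{equation}\label{eq:G}
|G_A(F)|\le CV(F),\qquad G_A(F)\ge cV(F)-C|F-I|^2.
\end{equation}
Combining the second inequality with (W3), we see that
\begin{equation}\label{eq:qc}
\int_{B_1}V(Df)\le C\int_{B_1}G_A(Df)
\end{equation}
for every $f$ of finite energy that equals the identity near $\partial B_1$.

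The shell in Theorem \ref{thm:cut} cannot be taken arbitrarily thin for a given $u$. For this reason our Caccioppoli inequality has an error term.

\begin{lem}\label{le:cacc}
There is $\theta\in(0,1)$ with the following property. For every integer $k\ge1$ there is $\eta_k>0$ such that, if $u$ is a normalized minimizer defined on $B_2$ and $\int_{B_2}e_u\le\eta_k$, then
\[\int_{B_{1/2}}V(Du)\le\theta^k\int_{B_1}V(Du)+64k^2\int_{B_1}|u-x|^2.\]
\end{lem}
\begin{proof}
Let $\varepsilon=1/(8k)$, and let $\delta$ be given by Theorem \ref{thm:cut} for $M=1$. By Lemma \ref{le:sup}, we have $|u-x|\le\delta$ on $\overline{B_1}$ if $\eta_k\le1$ is small. Then $u\in\NN_\delta(B_1)$. Indeed, in case (B) the fiber over a point $y$ with $|y|<1-\delta$ meets $B_1$ by degree theory. It is connected and misses $\partial B_1$, so it lies in $B_1$.

Let $r$, $S$ and $u^\pm$ be as in Theorem \ref{thm:cut}. The mapping $u^+$, extended by $u$, is an admissible competitor. In case (B) this holds because its fibers over $B_{1-\varepsilon}$ are those of $u^+$, while its other fibers are those of $u$. By minimality and \eqref{eq:G},
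\[\int_{B_{r+\varepsilon}}G_A(Du)\le\int_{B_{r+\varepsilon}}G_A(Du^+)\le C\int_SV(Du^+).\]
On the other hand, \eqref{eq:qc} applied to $u^-$ gives
\[\int_{B_{r-\varepsilon}}V(Du)\le C\int_{B_1}G_A(Du^-)\le C\int_{B_{r+\varepsilon}}G_A(Du)+C\int_S\big(V(Du)+V(Du^-)\big).\]
Combine these inequalities with \eqref{eq:cut}, and add $C\int_{B_{r-\varepsilon}}V(Du)$ to both sides. With $\theta=C/(C+1)$, which does not depend on $k$, we get
\[\int_{B_{r-\varepsilon}}V(Du)\le\theta\int_{B_{r+\varepsilon}}V(Du)+\varepsilon^{-2}\int_S|u-x|^2.\]
Apply this with $r=\frac12+(2j-1)\varepsilon$ for $j=1,\dots,k$.
\end{proof}

For a local minimizer $h$ and a ball $B(x_0,\rho)\subset\Omega$, define the excess
\[\mathcal X(x_0,\rho,A)=\fint_{B(x_0,\rho)}V(A^{-1}Dh)\,dx.\]

\begin{lem}\label{le:decay}
There are $\tau\in(0,\frac18)$, $\eta>0$ and $C_0$ with the following property. If $A\in\mathcal K$ and $\mathcal X=\mathcal X(x_0,\rho,A)\le\eta$, then there is $A'\in\Mp$ with
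\[|A'-A|\le C_0\mathcal X^{1/2},\qquad\mathcal X(x_0,\tau\rho,A')\le\tau\mathcal X.\]
\end{lem}
\begin{proof}
The constants $\tau$ and $C_0$ are specified below, in terms of $n$, $W$ and $\mathcal K$ only. Suppose that no $\eta$ works. Then there are normalized minimizers $u_j$ on $B_1$, with matrices $A_j\to A\in\mathcal K$, for which the conclusion fails and
\[0<\lambda_j^2=\fint_{B_1}V(Du_j)\to0,\qquad\int_{B_1}(u_j-x)=0.\]
By \eqref{eq:V}, a subsequence of $w_j=(u_j-x)/\lambda_j$ converges weakly in $W^{1,2}(B_1)$, and strongly in $L^2(B_1)$, to a mapping $w$ with $\|w\|_{W^{1,2}}\le C$.

\textbf{Step 1: The linearized system.}
For $\psi\in C_c^\infty(B_1,\R^n)$ and small $t$, the mapping $u_j\circ(\id+t\psi)^{-1}$ is a competitor. By (W2) and \eqref{eq:multPhi} we may differentiate its energy at $t=0$. This gives
\[\int_{B_1}T_j(Du_j):D\psi=0,\qquad T_j(F)=W_{A_j}(F)I-F^TDW_{A_j}(F).\]
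Since $|T_j|\le C\Phi$, we have $|T_j(F)-T_j(I)-DT_j(I)[F-I]|\le CV(F)$. Divide by $\lambda_j$ and let $j\to\infty$. With $P=DW_A(I)$, we obtain
\[\int_{B_1}(P:Dw)\operatorname{div}\psi-(Dw^TP):D\psi-D^2W_A(I)[Dw,D\psi]\,dx=0.\]
The first two terms cancel after integration by parts. Applying (W3) to small smooth perturbations shows that $D^2W_A(I)$ satisfies the Legendre--Hadamard condition, uniformly for $A\in\mathcal K$. So $w$ solves an elliptic system with constant coefficients, and $|w|+|Dw|+|D^2w|\le C$ on $B_{1/2}$.

\textbf{Step 2: Improving the affine approximation.}
Put
\[P_j=I+\lambda_jDw(0),\qquad A_j'=A_jP_j,\qquad\tilde u_j(x)=\frac1{2\tau}P_j^{-1}\big(u_j(2\tau x)-\lambda_jw(0)\big).\]
Then $|A_j'-A_j|\le C_0\lambda_j$, which fixes $C_0$. The mapping $\tilde u_j$ is a normalized minimizer on $B_2$ with matrix $A'_j$. For large $j$ this matrix lies in a fixed compact neighborhood of $\mathcal K$, to which we apply Lemma \ref{le:cacc}. By \eqref{eq:multV} and Taylor's formula for $w$,
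\[\int_{B_2}V(D\tilde u_j)\le C\tau^{-n}\lambda_j^2,\qquad\limsup_{j\to\infty}\lambda_j^{-2}\int_{B_2}|\tilde u_j-x|^2\le C\tau^2.\]
So for each $k$ the hypothesis of Lemma \ref{le:cacc} holds for large $j$, and
\[\limsup_{j\to\infty}\lambda_j^{-2}\fint_{B_{1/2}}V(D\tilde u_j)\le C\big(\theta^k\tau^{-n}+k^2\tau^2\big).\]
Let $k$ be the least integer with $\theta^k\le\tau^{n+2}$. The right-hand side is then at most $C\tau^2\log^2(1/\tau)$, and we fix $\tau$ so that this is less than $\tau$. The mean on the left is the excess at the smaller scale with respect to $A_j'$. So the conclusion of the lemma holds for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Almost every $x_0\in\Omega$ is an $L^2$-Lebesgue point of $Dh$ and a Lebesgue point of $W(Dh)$, with $A=Dh(x_0)\in\Mp$. We have
\[V(A^{-1}F)\le C(A)\big(|F-A|^2+|W(F)-W(A)|\big),\]
and hence $\mathcal X(x_0,\rho,A)\to0$ as $\rho\to0$. Let $\mathcal K\subset\Mp$ be a closed ball centered at $A$. Given $\eta'>0$, we can fix $\rho$ so that $\mathcal X(x,\rho,A)<\eta'$ for all $x$ near $x_0$.

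If $\eta'$ is small, Lemma \ref{le:decay} can be iterated at each such $x$. It yields matrices $A_0=A,A_1,A_2,\dots$ with
\[\mathcal X(x,\tau^j\rho,A_j)\le\tau^j\eta',\qquad|A_{j+1}-A_j|\le C_0(\tau^j\eta')^{1/2},\]
where the second bound keeps all the $A_j$ in $\mathcal K$. By \eqref{eq:V} and Campanato's criterion, $Dh$ is $\frac12$-H\"older continuous near $x_0$, with values in $\mathcal K$.

Thus $h$ is a $C^{1,1/2}$-diffeomorphism near $x_0$. For smooth $\psi$ supported there and small $t$, the mapping $h+t\psi$ is a competitor in both cases. So $h$ solves the system $\operatorname{div}DW(Dh)=0$, which satisfies the Legendre--Hadamard condition. Difference quotients and Schauder estimates \cite{GM} show that $h$ is smooth near $x_0$. The set of points near which $h$ is smooth with $J_h>0$ is open, and we have shown that it has full measure.
\end{proof}

\section{Proofs of Theorems \ref{thm:free} and \ref{thm:cell}}
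Let $W(F)=|F|^p+\phi(\det F)$. Condition (W1) is clear. Convexity and \eqref{eq:phi} give $|t\phi'(t)|\le C\phi(t)$, and (W2) follows. For $A$ in a compact subset of $\Mp$ we have
\[|A+H|^p\ge|A|^p+p|A|^{p-2}A:H+c|H|^2.\]
Moreover, the mean of $\det(A+D\psi)$ equals $\det A$ for $\psi\in W^{1,n}_0(B_1,\R^n)$. Together with Jensen's inequality, this proves (W3).

\begin{proof}[Proof of Theorem \ref{thm:free}]
Assume \eqref{eq:mild}. By the restriction on $q$, there is $\beta\in(1-\frac1p,1)$ with $q(n\beta-1)<1$. For $0<t\le1$,
\[t\,\Phi(t^\beta FI_t^{-1})\le t+t^{1-(1-\beta)p}|F|^p+Ct^{1-q(n\beta-1)}\phi(\det F).\]
All three exponents of $t$ are positive. So (W4) holds, and case (A) of Theorem \ref{thm:general} applies.

Now let $n=3$ and $\phi(t)\ge ct^{-q}$ with $\frac3p+\frac1q<\frac12$. By H\"older's inequality, $K_h\in L^s(\Omega)$ for some $s>2$. Hence $h$ is open and discrete \cite{VM}. At a point of differentiability with $J_h>0$ the local index of $h$ is one, so $h$ is a homeomorphism on a neighborhood of that point. On this neighborhood $h$ is a local minimizer in the sense of case (B). Countably many such neighborhoods cover almost all of $\Omega$, and Theorem \ref{thm:general} applies in each of them.
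\end{proof}

\begin{lem}\label{le:closed}
Let $h_k\in\mathscr C_\varphi$ be bounded in $W^{1,3}(\Omega,\R^3)$, and suppose that each $h_k$ is orientation preserving or a homeomorphism. Then a subsequence converges uniformly and weakly to a mapping $h\in\mathscr C_\varphi$.
\end{lem}
\begin{proof}
Extend the $h_k$ to continuous mappings that are bounded in $W^{1,3}(\R^3,\R^3)$. Let $x\in\overline\Omega$ and let $t$ be small. By the Sobolev inequality on spheres, there is $\rho\in(t,\sqrt t)$ such that the oscillation of $h_k$ on $\partial B(x,\rho)$ is at most $C\log^{-1/3}(1/t)$, with $C$ independent of $k$ and $x$. If $B(x,\rho)$ meets $\partial\Omega$, then so does its boundary, since $\rho$ is small. Property \eqref{eq:hull} holds for homeomorphisms as well. It bounds the oscillation of $h_k$ on $B(x,t)\cap\overline\Omega$ by $C\log^{-1/3}(1/t)$ plus the oscillation of $\varphi$ on $B(x,\sqrt t)\cap\partial\Omega$. So the sequence is equicontinuous, and a subsequence converges uniformly and weakly to some $h$.

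Let $y\in\Omega'$. The set $h^{-1}(y)$ is a nonempty compact subset of $\Omega$. For small $\rho$ and large $k$,
\[h^{-1}(y)\subset h_k^{-1}(B(y,\rho))\subset h^{-1}(B(y,2\rho)).\]
The middle set is homeomorphic to $\R^3$ by Proposition \ref{prop:arm}. Hence $h^{-1}(y)$ is cellular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cell}]
By Lemma \ref{le:closed}, a minimizing sequence has a subsequence that converges weakly in $W^{1,p}$ to some $h\in\mathscr C_\varphi$. The Jacobians are nonnegative, so they converge to $J_h$ weakly in $L^1_{\rm loc}(\Omega)$ by \cite{Muller}. Since $|F|^p$ and $\phi$ are convex and lower semicontinuous, $h$ is a minimizer.

Let $h$ be any minimizer. The open set $G=h^{-1}(\Omega')$ has full measure in $\Omega$, because $|\partial\Omega'|=0$. The mapping $h\colon G\to\Omega'$ is cellular and is a local minimizer in the sense of case (B). By Theorem \ref{thm:general}, it is a smooth local diffeomorphism on an open set $\Omega_0\subset G$ of full measure. Its fibers are connected, so it is injective on $\Omega_0$. Finally, $\Omega'\setminus h(\Omega_0)\subset h(G\setminus\Omega_0)$, and the latter set is null.
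\end{proof}

We close by describing the scope of the method.

\begin{remark}
Adding $b|\cof F|^s$ to $W$, with $b\ge0$ and $s\ge1$, preserves each of the conditions {\rm(W1)--(W4)}, with $\beta$ as chosen above. So the regularity statements extend to these energies of Mooney--Rivlin type.

The bound on $q$ in \eqref{eq:mild} is the exponent at which H\"older's inequality begins to give $K_h\in L^{1/(n-1)}$, the integrability assumed in \cite{DOZZ}. From this exponent on, the collapse used in case {\rm(A)} is too expensive, and we rely on three-dimensional topology instead. Consequently, when $n=3$ and $\phi(t)$ behaves like $t^{-q}$ near zero with $q\ge\frac p{2p-3}$ and $\frac3p+\frac1q\ge\frac12$, our result concerns minimizers among cellular mappings only. We do not treat such strong blow-up for $n\ge4$. Nor do we treat the range $p<n$, which includes $p=2$, $n=3$, and in which deformations of finite energy may be discontinuous.
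\end{remark}

\end{document}
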